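# Equidistribution towards the Green current by counting points in fibres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a holomorphic endomorphism of $\mathbb P^k$ of degree $d\ge2$. We give a short proof of Parra's theorem that $d^{-n}(f^n)^*S$ converges to the Green current whenever the positive closed $(1,1)$-current $S$ of mass one has zero generic Lelong number along finitely many totally invariant varieties. The main step is a count of points in the fibres of $f^n$, followed by the Bedford–Taylor comparison principle. No hypothesis on singularities is needed, and for the family of varieties that we construct the condition is also necessary.

## 1. Introduction

Let $f:\mathbb P^k\to\mathbb P^k$ be holomorphic of algebraic degree $d\ge2$. Let $\omega$ be the Fubini–Study form, normalized so that $V=\omega^k$ is a probability measure. The Green current $T=\lim d^{-n}(f^n)^*\omega$ is positive and satisfies $f^*T=dT$. It can be written $T=\omega+dd^cg$ with $g$ continuous [S].

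An algebraic set $X$ is *totally invariant* if $f^{-s}(X)=X$ for some $s\ge1$. For a positive closed $(1,1)$-current $S$ and an irreducible $X$, let $\nu(S,X)=\inf_{x\in X}\nu(S,x)$ be the generic Lelong number. The condition $\nu(S,X)=0$ is what is meant in [P] by "$S$ has no mass on $X$"; see [P, §6.1]. The problem is to decide which $S$ of mass one satisfy

$$d^{-n}(f^n)^*S\longrightarrow T. \tag{1}$$

### Previous results

The problem was solved for $k=1$ by Brolin, Lyubich and Freire–Lopes–Mañé [B, L, FLM], and for $k=2$ by Favre–Jonsson [FJ1, FJ2]. In any dimension, (1) was proved by Fornæss–Sibony [FS] for generic $f$, and by Guedj [G] when all Lelong numbers of $S$ vanish. Dinh–Sibony [DS1, DS2] proved it when the potentials of $S$ are not identically $-\infty$ on any member of a finite family $\mathcal E_{\rm DS}$ of totally invariant varieties. Taflin [T] obtained exponential speed under the analogous condition along a finite family of periodic varieties.

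Parra's main theorem is the following.

> **Theorem A** ([P]). *Assume that the normalizations of all totally invariant algebraic sets have at worst isolated quotient singularities. Then there is a finite family $\mathcal E_f$ of irreducible totally invariant algebraic sets such that (1) holds whenever $\nu(S,X)=0$ for all $X\in\mathcal E_f$.*

He also proved this conclusion for $\mathcal E_{\rm DS}$, without the assumption [P, Theorem C]. That proof is the shortest route to such a statement that I know in the literature. It combines Demailly approximation with a convergence criterion of Guedj and with the Dinh–Sibony theorem.

Both the Dinh–Sibony theorem and Theorem A rest on self-intersection inequalities for currents and on an induction over totally invariant subvarieties, which may a priori be singular. Taflin's method uses an induction over invariant subvarieties, desingularization, and estimates for images of balls. Recently Luo–Meng [LM], and then Matsuzawa–Yoshikawa [MY], presented proofs that totally invariant subvarieties are linear. This makes the hypothesis of Theorem A automatic and removes the singularities from the first two proofs, but it leaves their other steps in place.

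### What is new

For a measurable function $h$ on $\mathbb P^k$, put

$$\ell(h)=\limsup_{n\to\infty}\ d^{-n}\int|h\circ f^n|\,dV .$$

Scale the distance on $\mathbb P^k$ to have diameter one. For an algebraic set $Z\ne\mathbb P^k$ put $\delta_Z=\log\operatorname{dist}(\cdot,Z)\le0$, with $\delta_\emptyset=0$. Call $Z$ a **trap** if $\ell(\delta_Z)>0$. Let $\mathcal E$ be the family of traps that are minimal for inclusion.

**Main Theorem.** *Let $f$ be any holomorphic endomorphism of $\mathbb P^k$ of degree $d\geq 2$.*

**(a)** *The family $\mathcal E$ is finite, and its members are irreducible and totally invariant.*

**(b)** *There is $C>0$ such that every positive closed $(1,1)$-current $S=T+dd^cu$ of mass one satisfies*
$$C^{-1}\max_{X\in\mathcal E}\nu(S,X)\ \le\ \ell(u)\ \le\ C\max_{X\in\mathcal E}\nu(S,X),$$
*where $\max\emptyset=0$.*

**(c)** *The convergence (1) holds if and only if $\nu(S,X)=0$ for all $X\in\mathcal E$.*

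This contains Theorem A, without its hypothesis. In §6 we check that it also gives Parra's theorems for his particular families $\mathcal E_f$ and $\mathcal E_{\rm DS}$.

The main novelty is the proof, which occupies §§3–5 and takes place entirely on $\mathbb P^k$. It uses no induction on subvarieties, self-intersection inequality, resolution of singularities or earlier equidistribution theorem. It assumes neither the finiteness nor the linearity of totally invariant varieties. The only dynamical result quoted is the existence of $T$.

To my knowledge, (b) and the necessary and sufficient condition (c) are also new for $k\ge3$. Finding such a condition is mentioned as an open problem in [DS1]. Parra conjectured necessity for $\mathcal E_f$. We prove it for the subfamily $\mathcal E$ and make no claim about the other members of $\mathcal E_f$.

## 2. Notation and classical tools

Add a constant to $g$ so that $g\ge1$. Let $\mathcal P$ be the set of functions $u\le0$, $u\not\equiv-\infty$, such that $u+g$ is $\omega$-plurisubharmonic. Every positive closed $(1,1)$-current of mass one is $T+dd^cu$ for some $u\in\mathcal P$. We write $\nu(u,\cdot)$ for the Lelong numbers of this current. The set $\mathcal P$ is convex and contains the nonpositive constants. It is stable under $\max$ and under

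$$Lu=d^{-1}\,u\circ f,$$

since $T+dd^cLu=d^{-1}f^*(T+dd^cu)$.

Fix a homogeneous lift $F:\mathbb C^{k+1}\to\mathbb C^{k+1}$ of $f$. For a homogeneous polynomial, or *form*, $P$, put $\|P\|([z])=|P(z)|/\|z\|^{\deg P}$.

We use four classical facts, none of which involves dynamics.

**(F1) Compactness and Hartogs' lemma** ([H, §3.2], [GZ1]). For each $c\geq 0$, the set $\{u\in\mathcal P:\sup u\ge-c\}$ is compact in $L^1(V)$. If $u_n\to v$ in $L^1$ within $\mathcal P$, then $\sup u_n\to\sup v$, and $\limsup u_n(x)\le v(x)$ at *every* point $x$. Elements of $\mathcal P$ that agree almost everywhere are equal.

**(F2) The comparison principle** ([BT], [GZ2, §1]). For bounded $\phi\in\mathcal P$, the Bedford–Taylor product $\operatorname{MA}(\phi)=(T+dd^c\phi)^k$ is a probability measure that does not charge proper algebraic sets. The product is local and commutes with local biholomorphisms. If $T+dd^c\phi\ge\varepsilon\omega$ with $\varepsilon>0$, then $\operatorname{MA}(\phi)\ge\varepsilon^kV$. For bounded $\phi,\chi\in\mathcal P$,
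$$\operatorname{MA}(\chi)\{\phi<\chi\}\le \operatorname{MA}(\phi)\{\phi<\chi\}.$$

**(F3) Łojasiewicz's inequality** ([BM, §6]). If finitely many holomorphic functions $h_i$ have common zero set $Z$, then locally $\max_i\log|h_i|\ge A(\delta_Z-1)$ for some $A>0$.

**(F4) The theorems of Nadel and Skoda** ([D, 5.6 and 5.7]). Let $u\in\mathcal P$ and $c>0$. The holomorphic germs $h$ for which $|h|^2e^{-u/c}$ is locally integrable form a coherent ideal sheaf. Its zero set $Z$ is contained in $\{x:\nu(u,x)\ge c\}$.

In (F4), the set $Z$ is a proper algebraic set by Chow's theorem. Applying (F3) to local generators of the sheaf gives

$$\int e^{A\delta_Z-u/c}\,dV<\infty\quad\text{for some }A>0. \tag{2}$$

**The functional $\ell$.** It is subadditive, positively homogeneous and monotone in $|h|$. It vanishes on bounded functions, and $\ell(Lh)=\ell(h)$.

For $u\in\mathcal P$ we have $\sup L^nu=d^{-n}\sup u\to0$. By (F1), the sequence $(L^nu)$ is relatively compact in $L^1$, so $\ell(u)<\infty$. Moreover, each cluster value has supremum $0$. A cluster value $v$ with $dd^cv=0$ is constant, hence zero. Therefore

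$$S=T+dd^cu\ \text{ satisfies (1)}\iff\ell(u)=0. \tag{3}$$

**Traps.** If $Z$ is cut out by finitely many nonzero forms $P_i$ of positive degree, put
$$u_Z=\max_i\frac{\log\|P_i\|}{\deg P_i}-g-\text{const}.$$
For a large enough constant we have $u_Z\in\mathcal P$ and, for some $A\geq 1$,

$$A(\delta_Z-1)\le u_Z\le\delta_Z/A . \tag{4}$$

The left inequality follows from (F3). The right one holds because $\|P_i\|$ is Lipschitz and vanishes on $Z$. Thus $Z$ is a trap if and only if $\ell(u_Z)>0$. Up to a bounded function, $Lu_Z$ is the function $u_{f^{-1}(Z)}$ built from the forms $P_i\circ F$. Hence

$$Z\text{ is a trap}\iff f^{-1}(Z)\text{ is a trap}. \tag{5}$$

By Noetherianity, every trap contains a member of $\mathcal E$. The empty set is not a trap, and $|\delta_{Z\cup Z'}|\le|\delta_Z|+|\delta_{Z'}|$. So the members of $\mathcal E$ are nonempty and irreducible.

## 3. The fibre lemma

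The key observation is that a lower bound for $u$ at a single point of each fibre of $f$ is enough to give convergence.

**Lemma 1.** *Let $u,w\in\mathcal P$ satisfy*
$$\max_{f(x)=y}u(x)\ \ge\ w(y)/d\qquad\text{for all }y\in\mathbb P^k.$$
*If $\ell(w)=0$, then $\ell(u)=0$.*

*Proof.* Suppose that $L^nu\to v\in\mathcal P$ in $L^1$ as $n\to\infty$ in an infinite set $N$. We must show that $v=0$. Put
$$\phi=\max(v,-1),\qquad m=\operatorname{MA}(\phi).$$

*Step 1: $m$ is uniform on the fibres of every iterate.* Fix $p\ge1$. By (F1), a subsequence of $(L^{n-p}u)_{n\in N,\,n\geq p}$ converges almost everywhere to some $v_p\in\mathcal P$. Preimages of null sets under $f^p$ are null, so $v=L^pv_p$ almost everywhere, hence everywhere. Thus $\phi=L^p\phi_p$, where $\phi_p=\max(v_p,-d^p)$. In particular, $\phi$ is constant on the fibres of $f^p$, and
$$T+dd^c\phi=d^{-p}(f^p)^*(T+dd^c\phi_p).$$
The map $f^p$ is a covering of degree $d^{kp}$ over its regular values, and our measures do not charge proper algebraic sets. So for every Borel set $B$,

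$$m(B)=d^{-kp}\int\#\big(B\cap f^{-p}(y)\big)\ d\operatorname{MA}(\phi_p)(y), \tag{6}$$

where $y$ runs over the regular values of $f^p$.

*Step 2: counting.* Fix $0<\varepsilon<1$ and put
$$U_n=\{L^nu>\phi+\varepsilon\},\qquad W_n=\{L^{n+1}w>\phi+\varepsilon\}.$$
By (F1), $\limsup_{n\in N}L^nu\le v\le\phi$ everywhere. Each point therefore lies in $U_n$ for only finitely many $n\in N$. By dominated convergence, $m(U_n)\to0$ along $N$.

Let $y$ be a regular value of $f^{n+1}$ whose fibre meets $W_n$. Both $\phi$ and $L^{n+1}w$ are constant on this fibre, so all its $d^{k(n+1)}$ points lie in $W_n$. Choose $x\in f^{-1}(y)$ with $u(x)\ge w(y)/d$. At the $d^{kn}$ points of $f^{-n}(x)$ we have $L^nu\ge L^{n+1}w$, so these points lie in $U_n$. Now (6), with $p=n+1$, gives
$$m(W_n)\le d^k\,m(U_n)\longrightarrow0\qquad(n\in N).$$

*Step 3: comparison.* Put
$$\psi_n=\max(L^{n+1}w,-1),\qquad \chi_n=(1-\varepsilon)\psi_n-\varepsilon g-\varepsilon .$$
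Then $\chi_n$ is a bounded element of $\mathcal P$, and
$$T+dd^c\chi_n=(1-\varepsilon)(T+dd^c\psi_n)+\varepsilon\omega\ge\varepsilon\omega .$$
Since $-g\le-1\le\psi_n$, we have $\chi_n\le\psi_n-\varepsilon$. As $\phi\ge-1$, this gives $\{\phi<\chi_n\}\subset W_n$. By (F2),
$$\varepsilon^k\,V\{\phi<\chi_n\}\le\operatorname{MA}(\chi_n)\{\phi<\chi_n\}\le m\{\phi<\chi_n\}\le m(W_n)\longrightarrow0\qquad(n\in N).$$

Since $\ell(w)=0$, we have $\psi_n\to0$, and so $\chi_n\to-\varepsilon(g+1)$, in $L^1$. It follows that $\phi\ge-\varepsilon(g+1)$ almost everywhere. Letting $\varepsilon\to0$ gives $\phi=0$, that is, $v=0$. ∎

The fact that cluster values are pull-backs under every iterate is also used in [DS1]. The perturbation in Step 3 comes from the usual proof of the domination principle.

## 4. Proof of part (a)

For an algebraic set $Z\neq\mathbb P^k$, put
$$Z^\flat=\{y:\ f^{-1}(y)\subset Z\}\ \subset f(Z).$$

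The components of $F$ have no common zero other than the origin. By the Nullstellensatz, $R=\mathbb C[z_0,\dots,z_k]$ is therefore generated as a module over $\mathbb C[F_0,\dots,F_k]$ by finitely many forms $e_j$. Let $a$ be their largest degree.

**Lemma 2.** *If $Z$ is cut out by forms of degree at most $b$, then $Z^\flat$ is cut out by forms of degree at most $(a+b)/d$. If $Z$ is a trap, then so is $Z^\flat$.*

*Proof.* For $P\in R$, consider the trace
$$\operatorname{Tr}P(\zeta)=\sum_{F(z)=\zeta}P(z),$$
where preimages are counted with multiplicity. It is an entire function, because $F$ is a finite branched covering. By homogeneity, the trace of a form of degree $e$ is either zero or a form of degree $e/d$. Also $\operatorname{Tr}((Q\circ F)P)=Q\operatorname{Tr}P$.

Let $Z$ be cut out by forms $P_i$ of degree at most $b$, and let $I$ be the ideal they generate. Then $\operatorname{Tr}(I)$ is the ideal generated by the forms
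$$Q_{ij}=\operatorname{Tr}(e_jP_i),$$
which have degree at most $(a+b)/d$.

This ideal vanishes on $Z^\flat$. If $[\zeta]\notin Z^\flat$, then some $P_i$ is nonzero at some $z\in F^{-1}(\zeta)$. Multiply $P_i$ by a polynomial that is nonzero at $z$ and vanishes at the other points of $F^{-1}(\zeta)$. The trace of the product is nonzero at $\zeta$. So the $Q_{ij}$ cut out exactly $Z^\flat$.

For the second assertion, note that the preimage of the unit sphere under $F$ is bounded. The definition of the trace therefore gives
$$\log\|Q_{ij}\|(y)\le\max_{f(x)=y}\delta_Z(x)+O(1).$$
By (F3) and (4), there is then $A\ge1$ such that
$$\max_{f(x)=y}u_Z(x)\ge A\,\big(u_{Z^\flat}(y)-1\big)\qquad\text{for all }y .$$
Apply Lemma 1 to $u=u_Z/(Ad)$ and $w=u_{Z^\flat}-1$. It shows that if $Z^\flat$ is not a trap, then $Z$ is not a trap. ∎

*Proof of (a).* Let $X\in\mathcal E$. By Lemma 2 and (5), the set $f^{-1}(X^\flat)\subset X$ is a trap, so it equals $X$. Hence $f(X)=X^\flat$ is a trap, and

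$$f^{-1}(f(X))=X. \tag{7}$$

If $Z\subset f(X)$ is a trap, then $f^{-1}(Z)\subset X$ is a trap. So $f^{-1}(Z)=X$ and $Z=f(X)$. Thus $X\mapsto f(X)$ maps $\mathcal E$ to itself, and it is injective by (7).

Let $X_1,\dots,X_r$ be distinct members of $\mathcal E$, and put $Z_{i,n}=f^n(X_1\cup\dots\cup X_i)$. For each $n$, the sets $f^n(X_i)$ are distinct members of $\mathcal E$. They are irreducible and none contains another, so
$$Z_{1,n}\subsetneq Z_{2,n}\subsetneq\dots\subsetneq Z_{r,n}.$$

By (7), $Z_{i,n+1}=Z_{i,n}^\flat$. The iterates of $b\mapsto(a+b)/d$ converge to $a/(d-1)<a+1$. By Lemma 2, for large $n$ all $r$ sets $Z_{i,n}$ are therefore cut out by forms of degree at most $a$. The polynomials of degree at most $a$ in their ideals then form a strictly decreasing chain of $r$ nonzero vector spaces. Hence $r\le\dim R_{\le a}$.

So $\mathcal E$ is finite, and $f$ permutes it. If $f^s$ induces the identity permutation, then (7) gives $f^{-s}(X)=X$ for all $X\in\mathcal E$. ∎

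Traces of ideals were used by Chang–Luo [CL], together with vanishing theorems, to bound the number of totally invariant varieties. The contraction of degrees above is modelled on an argument for the Frobenius map in [BMS].

## 5. Proof of parts (b) and (c)

The next lemma is a form of the Jacobian volume estimates in [FS, FJ1, G].

**Lemma 3.** *There is a constant $C_0$, depending only on $f$, such that $\ell(h)\le C_0$ for every measurable $h\ge0$ with $\int e^h\,dV<\infty$.*

*Proof.* Write $(f^n)^*V=J_nV$, so that $\log J_n=\sum_{i<n}\log J_1\circ f^i$. We have $\log J_1=2\log\|\det DF\|+O(1)$, which is a multiple of an element of $\mathcal P$ plus a bounded function. Orbits of $L$ in $\mathcal P$ are bounded in $L^1$. So $\int|\log J_1\circ f^i|\,dV\le C_0d^i$ for some $C_0$ and all $i$, and therefore
$$\int|\log J_n|\,dV\le C_0d^n .$$
By Jensen's inequality and a change of variables,
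$$\int(h\circ f^n+\log J_n)\,dV\le\log\int e^{h\circ f^n}J_n\,dV=kn\log d+\log\int e^h\,dV .$$
Divide by $d^n$ and let $n\to\infty$. ∎

*Upper bound in (b).* We may assume that $u\in\mathcal P$. Let $c>\max_{X\in\mathcal E}\nu(u,X)$, and take $Z$ and $A$ from (F4) and (2). Since $\nu(u,\cdot)\ge c$ on $Z$, the set $Z$ contains no member of $\mathcal E$. So it is not a trap, that is, $\ell(\delta_Z)=0$.

By (2), Lemma 3 applies to $h=\max(A\delta_Z-u/c,\,0)$. Since $|u|/c\le h+A|\delta_Z|$, we obtain $\ell(u)\le C_0c$. Now let $c$ decrease to $\max_{X\in\mathcal E}\nu(u,X)$.

This passage from a current to an algebraic set follows the idea of [P], with (F4) in place of Demailly approximation.

*Lower bound in (b).* Let $\psi\le M$ be plurisubharmonic on a ball $B(x,r)$. The convexity of $\sup_{B(x,t)}\psi$ in $\log t$ gives
$$\psi(z)\le M+\nu(\psi,x)\log(|z-x|/r).$$
Apply this to local potentials of $S$ in finitely many charts, at every point $x$ of a given $X\in\mathcal E$. The constants $M$ and $r$ can be chosen independently of $x$. We get $u\le\nu(S,X)\,\delta_X+O(1)$, and hence
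$$\ell(u)\ge\nu(S,X)\,\ell(\delta_X).$$
This proves the lower bound, because $\mathcal E$ is finite and each $\ell(\delta_X)$ is positive.

Part (c) follows from (b) and (3). The Main Theorem, and with it Theorem A, is proved. ∎

## 6. Comparison with the earlier families

This section is not needed for the theorems as stated above. It shows that the hypotheses attached to the particular families in [P] imply ours.

**The family $\mathcal E_{\rm DS}$.** It consists of the irreducible components of the minimal nonempty proper algebraic sets $W$ with $f^{-1}(W)=W$. For $X\in\mathcal E$, the finite union $\bigcup_nf^n(X)$ contains such a $W$. Since $f$ permutes the components of $W$, one of them, say $X'$, lies in $X$. Then $\nu(S,X)\le\nu(S,X')$.

So the Main Theorem implies [P, Theorem C] and the Dinh–Sibony theorem quoted in §1. It also gives [P, Corollary B] by taking $k=3$, and [P, Corollary D] by taking $E=\bigcup_{X\in\mathcal E}X$.

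**The family $\mathcal E_f$.** Assume the hypothesis of Theorem A, under which Parra defines this family as follows [P, §4]. Let $Y$ be irreducible with $f^{-s}(Y)=Y$. Let $\pi:\tilde Y\to Y$ be its normalization, $\tilde f$ the lift of $f^s|_Y$, and $\mathcal C_n$ the critical divisor of $\tilde f^n$. Let $E_Y\subsetneq Y$ be the image of the set of points $y$ where $\operatorname{ord}_y\mathcal C_n$ has the maximal exponential growth rate, namely $d^s$. Since $\mathcal C_n$ increases with $n$, replacing $s$ by a multiple does not change $E_Y$. The family $\mathcal E_f$ is generated from $\mathbb P^k$ by repeatedly passing from $Y$ to the irreducible components of $E_Y$.

**Proposition 4.** $\mathcal E\subset\mathcal E_f$.

*Proof.* Let $X\in\mathcal E$, and let $Y\in\mathcal E_f$ be minimal among the members containing $X$. Suppose that $X\ne Y$. We show that $X\subset E_Y$, which contradicts minimality. Let $s$ be a common period of $X$ and $Y$, and put $q=\dim Y$.

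Build $u_X$ from generators of the ideal of $X$. One of these generators, $P$, does not vanish identically on $Y$. The function $L^{sn}u_X$ is locally bounded off $X$, so its generic Lelong number along every other member of $\mathcal E$ is zero. By (b),
$$0<\ell(u_X)=\ell(L^{sn}u_X)\le C\,\nu(L^{sn}u_X,X).$$
So there is $c>0$ such that

$$\operatorname{ord}_x(P\circ F^{sn})\ge c\,d^{sn}\qquad(x\in X,\ n\ge1). \tag{8}$$

The variety $\tilde Y$ has charts $(\mathbb C^q,0)/\Gamma$, where the finite linear group $\Gamma$ acts freely off the origin and is trivial at smooth points. Choose a volume form $\Omega$ on $\tilde Y$ that is smooth and positive in these charts. For small $\eta>0$, the function $\|P\|^{-2\eta}\circ\pi$ is $\Omega$-integrable. By a change of variables, $\|P\|^{-2\eta}\circ f^{sn}\circ\pi$ is $(\tilde f^n)^*\Omega$-integrable.

Let $y\in\pi^{-1}(X)$, and let $\zeta$ be the coordinate of a chart centred at $y$. The finite map $\tilde f^n$ lifts to a holomorphic map between the charts at $y$ and $\tilde f^n(y)$. Indeed, punctured balls are simply connected if $q\ge2$, and $\tilde Y$ is smooth if $q=1$. The Jacobian $j_n$ of this lift defines the pull-back of $\mathcal C_n$ to the chart. By (8), the function $|\zeta|^{-2\eta cd^{sn}}|j_n|^2$ is integrable near $0$. Hence
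$$\operatorname{ord}_0j_n>\eta c\,d^{sn}-q .$$

Orders of vanishing in the chart and on $\tilde Y$ agree up to a factor depending only on $\Gamma$, because the ring of $\Gamma$-invariants is generated by finitely many forms. So $\operatorname{ord}_y\mathcal C_n\ge c'd^{sn}$ for some $c'>0$ and all large $n$. Therefore $X\subset E_Y$. ∎
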